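\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\title{On the classification of right-angled\linebreak hyperbolic seven-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every right-angled polytope of finite volume in $\HH^7$
is cut by hyperplanes into copies of two blocks: the
Potyagailo--Vinberg seven-polytope, and a mirror section of the
Potyagailo--Vinberg eight-polytope. Consequently every right-angled
reflection lattice in this dimension is arithmetic or is a hybrid of
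arithmetic pieces belonging to two quadratic forms. The volumes of
these polytopes form the additive semigroup generated by the volumes
of the two blocks.
\end{abstract}

\section{Introduction}

Two right-angled hyperbolic polytopes with isometric facets can be
glued to form a third. One example therefore produces infinitely
many, and two incommensurable examples may produce nonarithmetic
reflection groups. The classification problem asks for the pieces
from which all such polytopes are assembled. In dimension three the
polytopes are described by Andreev's theorem. That theorem has no
direct analogue in higher dimensions, where the angle conditions are
overdetermined.

Several extremal questions have recently been settled.
Kolpakov~\cite{Sharp} proved that right-angled polytopes of finite
volume have dimension at most eight, so the examples of Potyagailo
and Vinberg~\cite{PV} reach the largest possible dimension. In
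dimension four, the smallest compact polytope is the
120-cell~\cite{GuoZheng}, and the two smallest ideal polytopes are
the 24-cell and its double~\cite{Optimal,Second}. The last result
rests on a cutting theorem: an ideal right-angled four-polytope whose
facets are octahedra or doubled octahedra is a chain of 24-cells.

We prove a cutting theorem in dimension seven, with no assumption on
the facets, the volume or arithmeticity. In this dimension hybrid
gluing yields infinitely many commensurability classes~\cite{Guo}.
We show that gluing two blocks accounts for every polytope.

\subsection{Main results}

All polytopes are convex and finite-sided, and have finite volume.
Both finite and ideal vertices are allowed. Let $\PP^n$,
$2\le n\le8$, be the Potyagailo--Vinberg polytopes. Put $\PP=\PP^7$,
and let $\QQ$ be the section of $\PP^8$ by a mirror of its symmetry
group $W(E_8)$. These are right-angled seven-polytopes with $56$ and
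$182$ facets respectively. Coordinates are given in
Section~\ref{sec:heights}.

\begin{theorem}[Two blocks]\label{thm:main}
Every right-angled polytope $P\subset\HH^7$ is cut by finitely many
hyperplanes into isometric copies of $\PP$ and $\QQ$. Each cutting
hyperplane is orthogonal to every facet, and to every other cutting
hyperplane, that it meets in $P$.
\end{theorem}

\begin{theorem}[Arithmetic pieces]\label{thm:hybrid}
Every right-angled polytope $P\subset\HH^7$ is cut by pairwise
disjoint hyperplane sections into right-angled polytopes with
arithmetic reflection groups. Each of these groups is conjugate to a
subgroup of finite index in the integral orthogonal group of
\[
 -x_0^2+x_1^2+\dots+x_6^2+x_7^2
 \qquad\text{or}\qquad
 -x_0^2+x_1^2+\dots+x_6^2+2x_7^2 .
\]
\end{theorem}

\begin{theorem}[The volume spectrum]\label{thm:volume}
The volumes of right-angled seven-polytopes are exactly the numbers
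$a\Vol(\PP)+b\Vol(\QQ)$, where $a,b$ are nonnegative integers, not
both zero.
\end{theorem}

Our estimates use the fact that a two-face has codimension five. They
do not settle the corresponding problem in dimensions five and six.

\subsection{Outline of the proof}

The argument works with faces of dimensions two and three, and uses
no computer calculation.
\begin{enumerate}
\item We study planar tilings by three polygons with marked ideal
vertices. Two walls of such a tiling cannot be at a small positive
distance. A parity condition is the only obstruction to placing a
subdivided boundary arc in a tiling.
\item We order the two-faces of $P$ by the heights of their facets
above an interior point, and tile them from the highest downwards.
Each new face inherits subdivisions on most of its boundary. We check
the parity condition by following planes around a three-face. The
part of the new face that is not yet determined is then small enough
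to be identified directly.
\item The walls of these tilings assemble into hyperplanes orthogonal
to $\partial P$. After cutting along them, every two-face is a single
tile. A last height estimate shows that each piece is $\PP$ or $\QQ$.
\end{enumerate}

\subsection{Previous work}

The polytopes $\PP^n$ are described in~\cite{PV,ERT}. The two forms
in Theorem~\ref{thm:hybrid} are equivalent to forms whose reflection
groups were found by Vinberg~\cite{Units}. Hybrid gluing is due to
Gromov and Piatetski-Shapiro~\cite{GPS}. It was applied to Coxeter
polytopes in high dimensions by Vinberg~\cite{Hybrid}, and to
right-angled polytopes by Guo~\cite{Guo}. We claim no novelty for the
blocks or for their gluings; our result is that there are no other
examples.

Choosing a facet farthest from an interior point goes back to
Nikulin~\cite{Nikulin}. Kolpakov~\cite{Sharp} iterated the projection
to such a facet to bound the dimension. We use his descent in
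Section~\ref{sec:recognition}, and the same height identity underlies
our induction over all two-faces. The plan of cutting along orthogonal
sections and recognizing the pieces by propagation
follows~\cite{Second}.

\section{Heights and the two blocks}\label{sec:heights}

We use the form of signature $(1,n)$ with orthogonal basis
$\ell,e_1,\dots,e_n$, where $\ell^2=1$ and $e_i^2=-1$. A facet is
denoted by its normal $f$, with $f^2=-1$ and $x\cdot f\ge0$ on the
polytope. We recall some standard properties of right-angled
polytopes~\cite{Vinberg,PV}. Distinct facets satisfy
\begin{equation}\label{eq:gap}
 f\cdot g\in\{0\}\cup[1,\infty).
\end{equation}
The product is zero exactly when they are adjacent. A cusp section is
a rectangular box, and the product is one exactly when the two facets
are opposite at a cusp. If $\delta$ is a future null vector at that
cusp, then $f+g=t\delta$, where the \emph{width} $t$ is the distance
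between the facets on the horosphere $x\cdot\delta=1$.

A face $\Phi$ of positive dimension is the intersection of a set of
mutually orthogonal facets, its \emph{frame}. It is right-angled. Its
facets are cut out by the facets orthogonal to the frame, and we
denote them by the same letters. Let $z$ be a timelike vector
representing an interior point; we do not normalize $z^2$. The
\emph{height} of $f$ is $z\cdot f>0$. The projection of $z$ to the
span of $\Phi$ lies in the relative interior of $\Phi$, and is given by
\begin{equation}\label{eq:projection}
 z_\Phi=z+\sum_f(z\cdot f)f,\qquad
 z_\Phi^2=z^2+\sum_f(z\cdot f)^2,
\end{equation}
where $f$ runs over the frame. The facets of $\Phi$ have the same
heights for $z_\Phi$ as for $z$.

Projection to a subspace containing a timelike vector does not
decrease $z^2$. Hence, for $w$ timelike, $\delta,\delta'$ independent
future null vectors, and $f$ a normal with $p=\delta\cdot f>0$,
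\begin{equation}\label{eq:bounds}
 z^2\le\frac{(z\cdot w)^2}{w^2},\qquad
 z^2\le\frac{2(z\cdot\delta)(z\cdot\delta')}{\delta\cdot\delta'},\qquad
 z^2\le\frac{2(z\cdot\delta)(z\cdot f)}{p}+\frac{(z\cdot\delta)^2}{p^2}.
\end{equation}

\begin{lemma}\label{lem:small}
Suppose a right-angled polygon has an interior vector $z$ with
$z^2>5$ and all heights at most one. Then it is a triangle with
exactly one finite vertex.
\end{lemma}
\begin{proof}
The perpendiculars from $z$ to consecutive sides $f,f'$, of heights
$h,h'$, make an angle $\theta$ with
\[
 \cos\theta=\frac{hh'-z^2(f\cdot f')}{\sqrt{(z^2+h^2)(z^2+h'^2)}}.
\]
At a finite vertex this is less than $1/6$, so $\theta>80^\circ$. At
an ideal vertex it is less than $-2/3$, so $\theta>131^\circ$. These
angles sum to $360^\circ$. A right-angled quadrilateral has an ideal
vertex, and a triangle has at most one right angle. Only the stated
case remains.
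\end{proof}

The following description is taken from~\cite{PV,ERT}. The polytope
$\PP^n$ is a chamber of the group generated by reflections in the
integral vectors $f$ with $f^2=-1$. It has a vertex $\ell$ with facets
$e_1,\dots,e_n$. For $3\le n\le8$, the reflections in $e_i-e_j$ and
$\ell-e_i-e_j-e_k$ generate a group of symmetries that is transitive
on facets, and the facet $e_n$ is $\PP^{n-1}$. The polyhedron $\PP^3$
is a bipyramid with ideal vertices $\ell-e_i$ and apices $\ell$ and
$2\ell-e_1-e_2-e_3$. The facets of $\PP^8$ are $K+r$, where
$K=3\ell-\sum e_i$ and $r$ runs over the $240$ roots of $E_8$ in
$K^\perp$.

Let $s$ be the reflection in $e_7-e_8$, and put
\[
 \QQ=\PP^8\cap(e_7-e_8)^\perp.
\]
At a finite point of the mirror, $s$ permutes the mutually orthogonal
facets through that point. Being a reflection, it exchanges at most
one pair. Thus $\QQ$ is right-angled. Its facets come from the $126$
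facets fixed by $s$ and the $56$ adjacent pairs exchanged by $s$. The
latter $56$ are ridges of $\PP^8$. They are isometric to $\PP^6$, and
no two of them are adjacent.

\section{Three marked tiles}

A \emph{mark} at an ideal vertex is a future null vector representing
it. Finite vertices are represented by unit vectors. A \emph{tile} is
an isometric copy of one of the following marked right-angled
polygons.
\begin{center}
\begin{tabular}{cllc}
\toprule
Tile&Vertices&Edges&Cusp widths\\\midrule
$T$&$\ell,\ \ell-e_1,\ \ell-e_2$&$A,B,A$&$1$\\
$I$&three null vectors with pairwise products $1$&$B,B,B$&$\sqrt2$\\
$L$&$\ell,\ \sqrt2\ell-e_1,\ \sqrt2\ell-e_1-e_2,\ \sqrt2\ell-e_2$
 &$C,A,A,C$&$\sqrt2$\\
\bottomrule
\end{tabular}
\end{center}
An edge of kind $A$ has one ideal end, and an edge of kind $B$ has
two. In both cases the end vectors have product $1$. An edge of kind
$C$ is compact, and its end vectors have product $\sqrt2$.

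A \emph{tiling} is locally finite and edge-to-edge, and adjacent
tiles have the same marks on their common edge. A \emph{tessellation}
is a tiling of $\HH^2$. Four tiles meet at each interior vertex, so
the edges continue along geodesics, called \emph{walls}. Walls that
cross are orthogonal. Widths are at least one, so the tiles at an
ideal vertex of a tessellation fill a horoball and share one mark.

Fix an edge of a tile. We assign a \emph{type} in $\mathbb Z/2$ to
each of its ends. At a finite end the type is $0$ or $1$ according as
the other edge of the tile there has kind $A$ or $C$. At an ideal end
it is $0$ or $1$ according as the width is $1$ or $\sqrt2$. In a
tiling, each side of a wall thus has a type at every vertex on the
wall. The table gives four properties.
\begin{enumerate}
\item[(T1)] There are exactly two ways to attach a tile to a given
side of an edge. They are distinguished by the type at either end.
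The types at the two ends differ exactly when the edge has kind $C$.
\item[(T2)] Every tile has an even number of edges of kind $C$. Hence
so does the boundary of every tiled polygon.
\item[(T3)] The two edges at an ideal vertex of a tile have different
kinds exactly when the width is $1$.
\item[(T4)] If a geodesic $\kappa$ is a finite union of edges, the
number $c=c(\kappa)$ of edges of kind $C$ is determined by its end
vectors, and their product is at least one.
\end{enumerate}
For (T4), put $\epsilon=1+\sqrt2$. Unless $\kappa$ is one edge of kind
$B$, the product is $(\epsilon^c+\epsilon^{-c})/2$, $\epsilon^c$ or
$2\epsilon^c$, according as $\kappa$ has zero, one or two ideal ends.

\begin{lemma}\label{lem:retile}
Let $\Pi$ be a half-plane bounded by a wall $u$ of a tessellation.
There is a tessellation that agrees with the given one outside $\Pi$
and has a prescribed type on the side $\Pi$ at one vertex of $u$.
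\end{lemma}
\begin{proof}
By (T1), the prescribed type determines a row of tiles along $u$ in
which consecutive tiles share an edge. The perpendiculars at the
finite vertices of $u$ divide $\Pi$ into strips, one for each tile of
the row. A strip is bounded by side lines of its tile, so we can fill
it with images of that tile under its reflection group. Two adjacent
fillings agree on their common ray. Indeed, they have the same first
edge there. If it has kind $A$ it is the whole ray, and if it has kind
$C$ the ray consists of its successive reflections.
\end{proof}

Call the marks and the unit normals of the walls the \emph{objects} of
a tessellation.

\begin{lemma}[No short distances]\label{lem:discrete}
Any two objects $x,y$ of a tessellation satisfy
$|x\cdot y|\in\{0,1\}\cup[\sqrt2,\infty)$. If $x$ is a mark and
$|x\cdot y|=1$, then the geodesic from $x$ to the ideal point $y$, or
the perpendicular from $x$ to the wall $y$, is an edge.
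\end{lemma}
\begin{proof}
We may assume that $x,y$ have no finite or ideal point in common.
Let $\gamma$ be the geodesic joining them, perpendicular to those
that are walls. Choose the signs of normals so that they are positive
inside $\gamma$. A wall crossing $\gamma$ at an interior point cannot
end at a mark $x$. Nor can it cross a wall $x$, since two
perpendiculars to a line do not meet. The same holds for $y$, so such
a wall separates $x$ from $y$. We use induction on the finite number
of separating walls.

If there are none, $x$ and $y$ belong to one tile, and the assertions
follow from the table. Otherwise let $u$ be a separating wall, and
write $x_u=x+(x\cdot u)u$. Then
\begin{equation}\label{eq:separate}
 x\cdot y=x_u\cdot y_u+|x\cdot u|\,|y\cdot u|,
\end{equation}
and $x_u,y_u$ are future timelike or null. By induction, the last
term is at least $\sqrt2$ unless both its factors equal one.

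Suppose they do. If $x$ is a mark, then $x_u$ is a finite vertex on
$u$, again by induction. If $x$ is a wall, it is asymptotic to $u$.
Their common end is an ideal vertex. Otherwise $u$ would end in
infinitely many edges of kind $C$, and a uniform neighborhood of that
end would meet no other walls except perpendiculars to $u$. Hence
$x_u=t\delta$ for a mark $\delta$ and some $t\ge1$. The same applies
to $y_u$. The two vectors do not represent the same ideal point, so
(T4) gives $x_u\cdot y_u\ge1$. Thus $x\cdot y\ge2$.
\end{proof}

\section{Placing a boundary arc in a tessellation}

Truncate the ideal vertices of a convex polygon by small horocycles.
A \emph{marked arc} is an arc of the truncated boundary that turns
only through right angles, together with the following data.

A mark is chosen at each visit to an ideal vertex. The arc is divided
into \emph{pieces}, each of which is either an edge of kind $A$, $B$
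or $C$ for these marks, or a horocyclic interval of width $1$ or
$\sqrt2$. When the arc passes through a cusp from one geodesic piece
to another, we require the rule (T3): their kinds differ exactly when
the number of intervening widths equal to $1$ is odd.

The arc \emph{lies in} a tiling if its geodesic pieces are edges and
its horocyclic pieces are cusp sections of tiles, with the same marks.

Suppose two pieces leave a geodesic $\kappa$ perpendicularly, on the
same side, at junctions $q,q'$ interior to the arc. Here $\kappa$ ends
at $q$ and $q'$; a junction on a horocycle stands for the corresponding
ideal end. Give a piece type $0$ if it has kind $A$ or width $1$, and
type $1$ if it has kind $C$ or width $\sqrt2$. We call $\kappa$ a
\emph{conflict} if it can be divided into edges, with the given marks,
and the types of the two pieces do not differ by $c(\kappa)$ modulo
two. A conflict may be a chord or a side of the polygon. By (T1), an
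arc lying in a tiling has no conflict.

\begin{lemma}\label{lem:develop}
A marked arc without conflicts lies in a tessellation. The arc is
allowed to be the whole boundary.
\end{lemma}
\begin{proof}
Begin with a tessellation containing one piece, chosen geodesic if
possible. Add the other pieces one at a time, at either end. A
geodesic piece leaving a cusp is already an edge, by (T3).

Any other new piece starts at a junction $q$ on a wall $u$, and enters
perpendicularly an open half-plane $\Pi$ bounded by $u$. It lies in
the tessellation exactly when its type equals the type of the side
$\Pi$ at $q$. If no earlier piece meets $\Pi$, we arrange this by
Lemma~\ref{lem:retile}, without disturbing the earlier pieces.

Otherwise follow the arc back from $q$ until it first enters $\Pi$,
at a junction $q'$ on $u$. It enters along a piece perpendicular to
$u$. The part of $u$ from $q'$ to $q$ is a union of edges and is not a
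conflict. By (T1), the type at $q$ is already the required one.
\end{proof}

\section{Following a plane around a three-face}\label{sec:three}

In this section and the next, $\Phi$ is a right-angled
three-polytope with an interior vector $z$ such that $z^2>4$. A facet
is \emph{high} if its height exceeds one, and \emph{low} otherwise. We
assume that the high facets are tiled, and that these tilings have the
same vertices and marks on common edges.

A \emph{division plane} is a plane orthogonal to a high facet along an
interior wall of its tiling. If two adjacent facets at a cusp are
high, then all high facets there have the same mark $\delta$. The
cusp is \emph{discordant} if at least three of its four facets are
high, and two opposite high facets have different sets of division
planes through it.

The boundary of a low facet $G$ inherits some data. Each side shared
with a high facet is divided into edges. If the facet opposite $G$ at
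a cusp is high, and so is at least one side of $G$ there, we divide
the horocyclic side of $G$ in the same way as that of the opposite
facet.

\begin{proposition}\label{prop:three}
Suppose that $z\cdot\delta\le2$ at every discordant cusp. Then:
\begin{enumerate}
\item[(a)] there are no discordant cusps;
\item[(b)] each connected part of the data inherited by a low facet is
a marked arc lying in a tessellation.
\end{enumerate}
\end{proposition}

We keep this hypothesis for the rest of the section.

\subsection{Traces}

Call a cusp \emph{regular} if two adjacent facets there are high, it
is not discordant, and $z\cdot\delta>1$. Low facets and irregular
cusps are called \emph{stops}.

Let $H$ be a division plane or the plane of a high facet. We walk
along the truncated boundary of $H\cap\Phi$. In the first case we
start on an interior wall of a high facet $f$. In the second we start
on an edge shared with another high facet $f$. The tiling of $f$
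divides this side into edges.

At a finite end the next facet $g$ is orthogonal to $H$. If $g$ is
high, we continue along edges of its tiling. At a regular cusp, one of
the two facets parallel or equal to $H$ is high, and we divide the
horocyclic side as that facet does. We arrive at the facet $g$
opposite $f$. If $g$ is high, it has the same division planes there as
$f$, and we continue along it. The walk halts at a stop. A
\emph{trace} is a portion of such a walk, in either direction.

A trace is a marked arc. Indeed, the rule (T3) holds for a high facet
$k$ parallel to $H$, and in passing from $k$ to $H$ we cross the same
widths on $f$ as on $g$. If a trace lies in a tessellation, any stop
at its ends is an object of that tessellation.

If a trace halts at a cusp with mark $\delta$, then
\begin{equation}\label{eq:stop}
 z\cdot\delta\le2,\qquad\text{and }z\cdot\delta\le1
 \text{ unless the cusp is discordant.}
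\end{equation}
Only the case with no two adjacent high facets needs comment. The
trace then arrives on an interior wall between two low facets $k,k'$.
Thus $k+k'=t\delta$ with $t\ge2$, and $z\cdot\delta\le1$.

Fix a side of $H$, the inner side if $H$ is a facet. The tilings of
the facets along which we walk assign to that side a \emph{transverse
type} at each junction. It does not change at a corner or across a
regular cusp. By (T1), it changes exactly along pieces of kind $C$.
Together with (T2) and (T4), this gives the following principle.
\begin{enumerate}
\item[($*$)] Suppose a trace joins the ends of a geodesic $\kappa$,
and lies in a tessellation with a wall containing $\kappa$. Then the
transverse types at its ends differ by $c(\kappa)$ modulo two.
\end{enumerate}

\begin{lemma}\label{lem:trace}
Every trace lies in a tessellation.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:develop} it suffices to exclude conflicts. There
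are finitely many traces. Among their conflicts choose one, $\kappa$,
whose line is farthest from $z$. Let $q,q'$ be its ends, and let
$H=u^\perp$ be the plane of its trace. High facets are tiled, so $H$
is a division plane. Each finite end of $\kappa$ lies on a high facet
orthogonal to $\kappa$, and each ideal end is a regular cusp.

Let $H'$ be the plane through $\kappa$ orthogonal to $H$. At $q$ and
$q'$ it is a division plane or a high facet, and the two conflicting
types are transverse types for $H'$. Walk in $H'$ from $q$, into an
open side of $H$ not containing $z$, until reaching $q'$ or a stop.

This new trace has no conflict. The perpendicular from $z$ to the line
of any conflict has its foot on the conflict itself, because each
finite end lies on a facet orthogonal to that line. For the new trace,
this foot would be in the open half-plane of $H'$ beyond $\kappa$.
All points there are farther from $z$ than the line of $\kappa$ is.
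Hence the new trace lies in a tessellation, and the line of $\kappa$
is a wall of it.

Suppose the walk halts at a stop $x$ before reaching $q'$. Put
$p=|x\cdot u|$, and apply Lemma~\ref{lem:discrete}. If $x$ is a mark,
then $p\ge1$, because the ideal ends of $\kappa$ are regular. In that
case, and also if $x$ is a facet with $p\ge\sqrt2$, we have
$x_u^2\ge1$. Since $x$ lies beyond $H$, the
identity~\eqref{eq:separate} gives
\[
 z\cdot x\ge z_u\cdot x_u\ge\sqrt{z^2}>2.
\]
This is impossible for a stop.

It remains to consider a facet $x$ with $p=0$ or $1$. If $p=0$, then
$x$ is orthogonal to the line of $\kappa$. It cannot cross the
interior of $\kappa$. If it crossed the line beyond an end, it would
have negative product with the facet at that end. So $x$ is the facet
at an end, and is high. If $p=1$, the null vector $x_u$ represents an
end of the line. It has nonnegative product with the facets at the
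finite ends of $\kappa$, so it is an ideal end of $\kappa$. There $x$
is parallel to $H$, at width at least one beyond it. Hence
$z\cdot x\ge z\cdot\delta>1$, and again $x$ is high.

The walk therefore reaches $q'$. By ($*$), $\kappa$ is not a conflict.
\end{proof}

\subsection{Opposite facets agree at a cusp}

\begin{proof}[Proof of Proposition~\ref{prop:three}(a)]
Suppose the opposite facets $f,g$ disagree at a discordant cusp with
mark $\delta$. Put $d=z\cdot\delta\le2$. Consider the division planes
of $f$ through the cusp, together with the other two facets there.
Orient these parallel planes alike, and give a plane with normal $u$
the coordinate $y=(z\cdot u)/d$. We obtain a finite set
$Y_f\subset\mathbb R$ whose consecutive differences are $1$ or
$\sqrt2$. Define $Y_g$ in the same way.

Let $H$ be one of these planes, other than a low facet, and assume
that $d\le1$ or $|y|\ge1$. Follow $H$ from the cusp along $f$ to the
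first stop $x$. Suppose $x$ is not the original cusp. The facets
through that cusp orthogonal to $H$ are the high facets $f$ and $g$.
Hence $\delta\cdot x\ge1$ by Lemmas~\ref{lem:trace}
and~\ref{lem:discrete}. Apply~\eqref{eq:bounds} and~\eqref{eq:stop} to
the projection of $z$ to $H$. According as $x$ is a cusp or a facet,
we get
\[
 z^2+y^2d^2\le4d\qquad\text{or}\qquad z^2+y^2d^2\le2d+d^2.
\]
Under our assumption, each inequality gives $z^2\le4$, a
contradiction.

So the trace returns to the cusp along $g$, and bounds a tiled
polygon. By (T2), its transverse types at the two ends agree. Thus $y$
belongs to $Y_g$, and has the same neighbors in $Y_g$ as in $Y_f$.
The same holds with $f$ and $g$ exchanged.

If $d\le1$, this already gives $Y_f=Y_g$. If $d>1$, a facet with
$|y|\ge1$ is high. The two sets then have the same points outside
$(-1,1)$, with the same neighbors. They also have the same endpoints.
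It follows that they have the same first and last points inside
$(-1,1)$, if there are any. Neither set has more than two points in
that interval. Again $Y_f=Y_g$, a contradiction.
\end{proof}

\subsection{A low facet has no conflicts}

\begin{proof}[Proof of Proposition~\ref{prop:three}(b)]
By (a), the inherited data on a low facet $G$ satisfy (T3), for the
same reason as traces do. They therefore form marked arcs. Suppose one
of them has a conflict $\kappa$, with ends $q,q'$. Let $H$ be the
plane through $\kappa$ orthogonal to $G$. The conflicting types are
transverse types for $H$.

Follow the boundary of $H\cap\Phi$ from $q$, away from $\kappa$. This
trace starts at a stop $x_0$, which is the cusp $q$ if $q$ is an
irregular cusp, and is $G$ otherwise. It ends at a stop $x$. By (a),
any cusp among $x_0,x$ has $z\cdot\delta\le1$. They cannot both be
cusps, since Lemma~\ref{lem:discrete} and~\eqref{eq:bounds} would give
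$z^2\le2$. If the trace reached $q'$, then $\kappa$ would therefore
lie in a wall of its tessellation, contrary to ($*$).

Hence $x$ is neither $G$ nor the cusp $q'$. The facets at the finite
ends of $\kappa$ are high, and so are the facets opposite $G$ at its
ideal ends. Thus $x_0$ and $x$ have no finite or ideal point in
common. If one of them were a cusp, then $x_0\cdot x\ge1$
and~\eqref{eq:bounds} would give $z^2\le3$. So $x_0=G$, and $x$ is a
low facet with $x\cdot G\ge\sqrt2$. Its projection
$p=x+(x\cdot G)G$ is a finite point of $G\cap H=\kappa$.

We claim that $G$ and $x$ are the only low facets. Let $y$ be a third.
If $y\cdot G\ge1$, the vector $w=5G+4x+2y$ satisfies
\[
 w^2\ge40\sqrt2-25>31,\qquad 0<z\cdot w\le11.
\]
This gives $z^2<121/31<4$. Hence $y\cdot G=0$, and by symmetry
$y\cdot x=0$. Then $y$ is a low side of $G$ through $p$. No finite
point of $\kappa$ lies on a low side, so the claim follows.

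The whole boundary of $G$ is therefore marked. The preceding argument
shows that every conflict on it passes through the same point $p$.
Consider the boundary arc from $q$ to $q'$ that begins and ends with
the two conflicting pieces. A conflict of this arc would lie in an
open side of $\kappa$, and would miss $p$. So this arc lies in a
tessellation, in which $\kappa$ is part of a wall. By (T1), the types
at $q,q'$ differ by $c(\kappa)$, a contradiction.
Lemma~\ref{lem:develop} completes the proof.
\end{proof}

\section{Tiling a facet of height one}

We retain the hypotheses of Proposition~\ref{prop:three}.

\begin{proposition}\label{prop:fill}
A facet of $\Phi$ of height exactly one has a tiling in which all its
inherited marked arcs lie.
\end{proposition}

First let $G$ be any low facet. If a low facet $G'$ is opposite $G$ at
a cusp, call $a=G+G'$ a \emph{low cusp} of $G$. It satisfies
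$z\cdot a\le2$. The \emph{low objects} of $G$ are its low sides and
its low cusps. For a side $y$ and another low cusp $b=G+G''$,
\eqref{eq:gap} gives
\begin{equation}\label{eq:cuspgap}
 a\cdot y=G'\cdot y\in\{0\}\cup[1,\infty),\qquad
 a\cdot b=1+G'\cdot G''\in\{1\}\cup[2,\infty).
\end{equation}
Two objects \emph{touch} if they have a finite or ideal point in
common. Low objects that are consecutive around $G$ either touch or
are joined by a maximal marked arc.

\begin{lemma}\label{lem:cap}
If consecutive low objects $x,y$ do not touch, then
$x\cdot y\in\{1\}\cup[\sqrt2,\infty)$. If the product is one, at least
one of them is a cusp, and the cusps among them are marks of the
intervening arc. The geodesic joining $x$ to $y$ is then an edge of
kind $A$ or $B$, and the part of $G$ between this edge and the arc has
a tiling containing both.
\end{lemma}
\begin{proof}
The arc lies in a tessellation. If it ends at a low cusp $a$ with mark
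$\delta$, then $a=t\delta$, where $t$ is the width of a tiled high
facet. Thus $t=1$ or $t\ge\sqrt2$. Now apply
Lemma~\ref{lem:discrete}, noting that two sides with product one
touch. The part of $G$ in question is bounded by walls of the
tessellation, so it is a union of tiles.
\end{proof}

We call this tiled part a \emph{cap}. It may reduce to the edge
itself.

\begin{proof}[Proof of Proposition~\ref{prop:fill}]
Let $G$ have height one, so that $z_G^2>5$. By~\eqref{eq:bounds}
and~\eqref{eq:cuspgap}, distinct low cusps have product one. The
product of a low side with any other low object is less than $\sqrt2$,
since otherwise~\eqref{eq:bounds} gives $z_G^2\le2+2\sqrt2<5$.

If there is no marked arc, Lemma~\ref{lem:small} shows that $G$ can be
marked as a tile $T$. Suppose next that a maximal arc is the whole
boundary, or that its end objects coincide or touch. It is then the
only arc, and every side of $G$ lies on a wall of its tessellation, so
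$G$ is tiled. In all remaining cases every maximal arc bounds a cap,
and there is a low cusp.

\paragraph{At least two low cusps.}
Let $a,b$ be two of them, and let $u$ be a unit normal to the line
$ab$ in $G$. Every low side $y$ passes through $a$ or $b$. Otherwise
$w=a+b+y$ has $w^2\ge5$ and $z\cdot w\le5$, giving $z_G^2\le5$.

A third low cusp must be one of $a+b\pm\sqrt2u$. These two vectors
have product four, so at most one occurs. If one does, the three low
cusps span a tile $I$, and every low side is a side of this tile. Its
other sides bound caps, and $G$ is tiled.

Suppose there are exactly two low cusps. We treat the two sides of
$ab$ separately; consider $x\cdot u\ge0$. Apart from the line $ab$
itself, the possible low sides there are $\beta a-u$ and $\alpha b-u$,
with $1\le\alpha,\beta<\sqrt2$. If neither occurs, this part of $G$ is
a cap or has empty interior. If both occur, their product
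$\alpha\beta-1$ is less than one. Hence $\alpha=\beta=1$, and this
part is a tile $T$. If only $\beta a-u$ occurs, it is joined to $b$ by
an arc. Then $\beta=1$, and this part consists of a tile $T$ and a
cap. The last case is symmetric. All these tilings fit along the edge
$ab$.

\paragraph{Exactly one low cusp.}
Call it $a$. Two low sides $y,y'$ not through $a$ are orthogonal.
Otherwise $w=a+y+y'$ has $w^2\ge4$ and $z\cdot w\le4$. So there are at
most two such sides. One of them, $y_1$, is joined to $a$ by an arc.
Thus $a\cdot y_1=1$, and the edge from $a$ to $v=a+y_1$ bounds a cap.

Suppose $y_1$ is the only such side. Beyond it, the boundary returns
to $a$ along an arc or along a low side $g$ touching $y_1$. In the
first case $G$ is the union of two caps. If $g\cdot y_1=0$, it is one
cap. If $g\cdot y_1=1$, it is a cap together with a tile $T$. The
second ideal vertex of this tile lies between low sides, so no mark
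has been prescribed there.

Suppose there is a second such side $y_2$. If an arc joins $y_2$ to
$a$, then $a\cdot y_2=1$, and $G$ consists of a tile $L$ and two caps.
Otherwise $y_2$ touches a low side $g$ through $a$. We show that this
cannot happen.

\paragraph{The last configuration.}
Let $u$ be the unit normal to $av$ in $G$ that is positive on the side
away from the cap. Then
\[
 y_2=\alpha v-\sqrt{1+\alpha^2}\,u,\qquad g=ta-u,
\]
where $1\le\alpha=a\cdot y_2<\sqrt2$ and $t=g\cdot y_1<\sqrt2$. The
product $g\cdot y_2=\alpha t-\sqrt{1+\alpha^2}$ is zero or one. The
value one would give $t>1+1/\alpha>\sqrt2$. Hence
\[
 y_2=\alpha(v-tu),\qquad 1<t<\sqrt2.
\]

Write $a=G+G'$, and pass to the low facet $G'$. Since $G'\cdot y_1=1$,
it has low cusps $a$ and $b=G'+y_1$. We have
$a\cdot b=v\cdot a=v\cdot b=1$, and $u$ is orthogonal to $G'$, $a$
and $b$. Also $g$ is a low side of $G'$, with $g\cdot b=t$. By
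Lemma~\ref{lem:cap}, $g$ and $b$ are not consecutive. So $G'$ has
another low object between them, on the positive side of $u$.

We use two consequences of $z^2>4$ and the first bound
in~\eqref{eq:bounds}, obtained by taking for $w$ a sum of two or three
normals. Two low facets have product less than $3/2$. Among three low
facets, some two are orthogonal.

Suppose the additional object is a cusp $G'+x$. Each of $x,G,y_1$ has
product one with $G'$, so $x\cdot G=x\cdot y_1=0$. The cusp therefore
has product one with $a$ and $b$, and equals $a+b-\sqrt2u$. Its
product with $g$ is $t-\sqrt2<0$, which is impossible.

Suppose it is a side $x=\lambda a+\mu b-\gamma u$, where
$\gamma=\sqrt{1+2\lambda\mu}$. Then
\[
 x\cdot G=\mu,\quad x\cdot y_1=\lambda,\quad
 x\cdot g=t\mu-\gamma,\quad x\cdot y_2=\alpha(\lambda+\mu-t\gamma).
\]
It does not pass through $a$, so $1\le\mu<3/2$. If $\lambda=0$, then
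$x\cdot g>0$, and~\eqref{eq:gap} gives $\mu\ge2/t>t$. Hence
$x\cdot y_2>0$, and~\eqref{eq:gap} gives $\mu\ge t+1/\alpha>3/2$. If
$\lambda\ge1$, neither $x$ nor $g$ is orthogonal to $y_1$. Therefore
$x\cdot g=0$, that is, $\gamma=t\mu$. From $x\cdot y_2\ge0$ we obtain
\[
 \lambda\mu+\mu^2\ge t^2\mu^2=1+2\lambda\mu.
\]
Thus $\mu^2\ge1+\mu$, and again $\mu>3/2$. Both cases are impossible.
\end{proof}

\section{All two-faces can be tiled}

Return to a right-angled seven-polytope $P$. A \emph{division
hyperplane} of a tiled two-face is a hyperplane orthogonal to it along
an interior wall. At a cusp, the two-faces correspond to the edges of
a box. We call them parallel if these edges are parallel.

A family of tilings of all the two-faces is \emph{coherent} if they
have the same vertices and marks on common edges, and parallel
two-faces at a cusp have the same division hyperplanes through that
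cusp. Since the edge graph of a box is connected, each cusp then has a
single mark.

\begin{proposition}\label{prop:coherent}
The two-faces of $P$ have a coherent family of tilings.
\end{proposition}
\begin{proof}
Choose an interior vector $z$ for which all facets have different
heights $h(f)=z\cdot f$. For a face $\Phi$, let $S(\Phi)$ be the sum
of the heights in its frame. We tile the two-faces in nonincreasing
order of $S$. We keep agreement on common edges, together with the
following rule.
\begin{enumerate}
\item[(R)] Let $e$ be the lowest facet in the frame of a tiled
two-face $G$. Suppose that, at a cusp of $G$, the facet $e'$ opposite
$e$ and at least one side of $G$ are higher than $e$. Then $G$ has the
same mark and division hyperplanes there as the two-face obtained by
replacing $e$ with $e'$.
\end{enumerate}

Suppose all two-faces with $S>\lambda$ have been tiled in this way.
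Consider a three-face $\Phi$, a cusp of it, two opposite facets $f,g$
of $\Phi$ there, and a third facet $k$ of $\Phi$ there. Let $\theta$
be the least height among $f,g,k$ and the frame of $\Phi$. Call this
configuration \emph{bad} if $S(\Phi)+\theta>\lambda$ and the two-faces
$\Phi\cap f$ and $\Phi\cap g$ have different division hyperplanes at
the cusp. They have the same mark $\delta$, because both share an edge
with $\Phi\cap k$.

We claim that there are no bad configurations. Otherwise take $\theta$
maximal, and consider any bad configuration with this value. By (R),
the least height is not attained by $f$ or $g$. So $\theta=h(e)$,
where $e$ is $k$ or belongs to the frame. Let $e'$ be opposite $e$ at
the cusp.

Suppose $e'$ is higher than $e$. If $e=k$, replacing it by $e'$ gives
a bad configuration with larger $\theta$. If $e$ is in the frame, the
same replacement does so, by (R) applied to $\Phi\cap f$ and
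$\Phi\cap g$. Hence $e'$ is lower than $e$.

Moreover $e+e'=t\delta$ with $t\ge1$. If $e=k$, this follows from the
tiling of $\Phi\cap f$. If $e$ is in the frame, use instead the
two-face obtained from $\Phi\cap f$ by replacing $e$ with $k$. It has
larger $S$, so it is tiled, and it shares an edge at the cusp with
$\Phi\cap f$. We conclude that $z\cdot\delta<2\theta$.

Now fix such a $\Phi$, and use the interior vector
$z_\Phi/(\theta-\eta)$ for a small $\eta>0$. Its square exceeds four,
by~\eqref{eq:projection}. The high facets are those with
$h\ge\theta$, and they are tiled. Every discordant cusp gives a bad
configuration with value at least $\theta$, hence exactly $\theta$.
For small $\eta$, the hypothesis of Proposition~\ref{prop:three}
therefore holds. Part (a) gives a contradiction, and proves the claim.

Let $G$ be the next two-face to be tiled, and take $\lambda=S(G)$. Let
$e$ be the lowest facet in its frame, and let $\Phi$ be the three-face
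defined by the other four. Scale $z$ so that $h(e)=1$. Then
$z_\Phi^2>4$, the high facets of $\Phi$ are tiled, and by the claim
there are no discordant cusps. Proposition~\ref{prop:fill} gives a
tiling of $G$ that satisfies (R) and agrees with the earlier tilings
on its high sides. Every other two-face containing a low side of $G$
has smaller $S$, and has not yet been tiled. This completes the
induction.

Finally, the claim with $\lambda=0$ shows that opposite two-faces
agree at every cusp of every three-face. Hence all parallel two-faces
agree.
\end{proof}

\section{Cutting along the division hyperplanes}

\begin{lemma}\label{lem:cut}
Let $H$ be a division hyperplane of a coherent family. Then $H$ is
orthogonal to every facet of $P$ that it meets. The two halves of $P$
are right-angled and inherit coherent families. The division
hyperplanes of a half are exactly those of $P$ that meet its interior.
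\end{lemma}
\begin{proof}
Regard $H\cap P$, with its ideal points, as a convex polytope in the
Klein model. Call one of its vertices \emph{good} in either of two
cases: it is an interior division point of an edge of $P$ orthogonal
to $H$, or it is a cusp at which $H$ is a division hyperplane. There
is a good vertex, namely an end of a wall defining $H$.

By coherence, every edge of the section at a good vertex is an
interior wall of a two-face orthogonal to $H$. Its other end is again
good. The edge graph of the section is connected, so all its vertices
are good. A facet meeting $H$ contains one of these vertices. At a
finite vertex it contains an edge orthogonal to $H$. At a cusp it is
not parallel to $H$. In both cases it is orthogonal to $H$. Hence the
halves are right-angled.

Their old two-faces are unions of tiles. Their new two-faces have the
form $H\cap\Phi$, for three-faces $\Phi$ of $P$. Scale an interior
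vector of $\Phi$ so that its square exceeds four, all facets are high,
and all cusps are regular. The boundary of $H\cap\Phi$ is then a
trace, and Lemma~\ref{lem:trace} tiles the polygon. These tilings
inherit their edge and cusp divisions from $P$, so both families are
coherent.

A division point on a new edge lies on a wall of an old two-face.
Thus no new division hyperplane appears. Conversely, if a division
hyperplane of $P$ meets the interior of a half, its section has a
vertex strictly on that side of $H$. This vertex is good, so the
hyperplane is a division hyperplane of the half.
\end{proof}

Call a right-angled polytope \emph{elementary} if its cusps can be
marked so that every two-face is a single tile. There are finitely
many division hyperplanes. By Proposition~\ref{prop:coherent} and
repeated use of Lemma~\ref{lem:cut}, they cut $P$ into elementary
polytopes, and any two of them that meet in $P$ are orthogonal.

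\section{Recognizing an elementary piece}\label{sec:recognition}

At a finite vertex of an elementary polytope, let $b$ be the number
of edges of kind $C$. The other edges there have kind $A$.

\begin{lemma}\label{lem:unique}
An elementary polytope, with its marks, is determined up to isometry
by its dimension and the value of $b$ at one finite vertex.
\end{lemma}
\begin{proof}
Place two such polytopes so that their edges agree at the given
vertex. Truncate both by the horospheres $x\cdot\delta=\eta$, for a
small $\eta$. The results are combinatorially simple. Each of their
two-faces is a truncated tile or a rectangle, and by (T1) it is
determined by two consecutive sides. So if all edges agree at a
vertex, they agree at every adjacent vertex. By connectedness the
polytopes coincide.
\end{proof}

\begin{lemma}\label{lem:blocks}
The polytopes $\PP^n$ are elementary, with $b=0$. The polytope $\QQ$
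is elementary. Its values of $b$ are $1$ and $7$, and exactly one of
the six widths at each of its cusps is $\sqrt2$.
\end{lemma}
\begin{proof}
Use primitive integral null vectors as marks. Transitivity on facets
shows that all two-faces of $\PP^n$ are tiles $T$, and that all its
three-faces are marked copies of $\PP^3$.

A two-face of $\QQ$ is a two-face of $\PP^8$, or the section of a
three-face by a plane of symmetry. Put $\delta_i=\ell-e_i$. The
equatorial section of $\PP^3$ has vertices
$\delta_1,\delta_2,\delta_3$, and is $I$. The other three mirror
sections are equivalent to the quadrilateral with vertices
\[
 \ell,\qquad(\delta_1+\delta_2)/\sqrt2,\qquad
 2\ell-e_1-e_2-e_3,\qquad\delta_3,
\]
which is $L$. At the vertex $\ell$ of $\QQ$, six edges end at the
cusps $\ell-e_i$, $i\le6$, and the seventh is compact. So $b=1$ there.

By (T1), passing along an edge of kind $C$ reverses the other six
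types, and changes $b$ to $8-b$. Passing along an edge of kind $A$ or
$B$ preserves them. The remaining assertions follow by connectedness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the preceding lemmas, it remains to find a vertex with $b\le1$ in
an elementary seven-polytope $F_7$. Choose an interior vector $z$. For
$k=6,5,\dots,2$, let $F_k$ be a facet of $F_{k+1}$ of greatest height
$h_k$, and let $z_k$ be the projection of $z$ to $F_k$. Then
$h_6\ge\dots\ge h_2$, and~\eqref{eq:projection} gives
\begin{equation}\label{eq:descent}
 z_k^2>(7-k)h_k^2.
\end{equation}
By Lemma~\ref{lem:small}, $F_2$ is a tile $T$. Let $v$ be its finite
vertex.

Suppose that all edges of $F_k$ at $v$ have kind $A$, where
$2\le k\le5$. By Lemma~\ref{lem:unique} we may identify $F_k$ with
$\PP^k$. Assume that the remaining edge of $F_{k+1}$ at $v$ has kind
$C$. Since $\PP^k$ has no compact edges, (T1) shows that the width of
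$F_{k+1}$ transverse to $F_k$ is $\sqrt2$ at every cusp of $F_k$. The
two opposite facets there have heights at most $h_k$. Hence
$z\cdot\delta\le\sqrt2h_k$ for every mark $\delta$ of $F_k$. For a
timelike average $w$ of such marks, \eqref{eq:bounds} gives
\[
 z_k^2\le2h_k^2/w^2.
\]
For $k\le4$, average the marks $\ell-e_1,\dots,\ell-e_k$. Then
$w^2=1-1/k$, and $2/w^2\le7-k$. For $k=5$, average $\ell-e_1$ and
$2\ell-e_2-e_3-e_4-e_5$. The latter is the image of $\ell-e_2$ under
the reflection in $\ell-e_3-e_4-e_5$, so it is a mark. Now $w^2=1$,
and $2/w^2=7-k$. Each case contradicts~\eqref{eq:descent}.

By induction, all six edges of $F_6$ at $v$ have kind $A$. So $b\le1$
at $v$, and $F_7$ is isometric to $\PP$ or $\QQ$.
\end{proof}

\section{Arithmetic pieces and volumes}

\begin{proof}[Proof of Theorem~\ref{thm:hybrid}]
The blocks are the cells of a hyperplane arrangement in $P$, so they
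meet facet to facet. Suppose a cutting hyperplane $H$ separates a copy
of $\PP$ from a copy of $\QQ$ along a facet $F$. Let $R$ be a facet of
$F$ that lies on another cutting hyperplane $H'$. Four blocks surround
$R$.

Choose a finite vertex of $R\cong\PP^5$. Its five edges in $R$ have
kind $A$. By Lemma~\ref{lem:blocks}, each of the four blocks has $b=0$
or $b=1$ there. In the copy of $\PP$, both edges leaving $R$ have kind
$A$. In the copy of $\QQ$, the edge perpendicular to $H$ must therefore
have kind $C$. Since no block has $b=2$, both edges perpendicular to
$H'$ have kind $A$. Thus $H$ continues to separate $\PP$ from $\QQ$
beyond $R$, while $H'$ separates isometric blocks at $R$.

By connectedness, $H$ separates different blocks along all of
$H\cap P$. The same computation shows that two such sections cannot
meet. Cut along all of them. Each resulting piece is a union of blocks
of one kind.

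Adjacent blocks of the same kind are mirror images. Indeed, their
common facet contains a cusp, and by Lemma~\ref{lem:blocks} it
contains a tile $T$ there. So it has a finite vertex. The two blocks
share six edges at that vertex, and the permitted values of $b$
determine the kind of the seventh. The proof of Lemma~\ref{lem:unique}
identifies one block with the reflection of the other. Hence the
reflection group of a piece has finite index in that of its block.

The reflection group of $\PP$ preserves the integral lattice of the
first form. Each facet reflection of $\QQ$ is the restriction of an
integral reflection, or of a product of two commuting ones, that
commutes with $s$. It therefore preserves the lattice spanned by
$\ell,e_1,\dots,e_6,e_7+e_8$, which carries the second form up to
sign. Both reflection groups have finite covolume, so they have finite
index in the corresponding integral orthogonal groups.
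\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Theorem~\ref{thm:main} shows that every volume has the stated form.
Conversely, each block has two nonadjacent facets isometric to
$\PP^6$. Gluing two right-angled polytopes along a common facet gives
a right-angled polytope, and leaves unchanged the facets not adjacent
to the common one. We may therefore glue $a$ copies of $\PP$ and $b$
copies of $\QQ$ in a row. The result has volume
$a\Vol(\PP)+b\Vol(\QQ)$.
\end{proof}

\end{document}
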